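\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Au}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title{Failure of upper semi-continuity of the Aubry set for smooth Lagrangians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Aubry set of a $C^\infty$ Tonelli Lagrangian need not be upper semi-continuous. On a torus of large dimension we construct a smooth Riemannian metric and a segment of cohomology classes along which the Aubry set is the whole torus, except at one class, where it has measure zero. Semi-continuity also fails under perturbation by a smooth function. The construction yields a smooth vector field for which every point is chain recurrent while the Aubry set of its Ma\~n\'e Lagrangian is a null set, which answers a question of Fathi in the negative. The main step is to find a potential for a cost with infinite values, by solving a family of linear inequalities whose path sums are bounded.
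\end{abstract}
\maketitle

\section{Introduction}

Aubry--Mather theory associates with a Tonelli Lagrangian $L$ on a closed manifold a compact set $\Au(L)$, the (projected) Aubry set, which carries its action-minimizing dynamics \cite{mather93,FFR}. Subtracting closed one-forms from $L$ gives an Aubry set for each cohomology class, and variational constructions of connecting orbits move this class in small steps. One therefore wants to know whether the Aubry set is \emph{upper semi-continuous}, that is, whether each neighborhood of $\Au(L)$ contains the Aubry sets of all small perturbations of $L$.

Mather \cite[\S18]{mather04} showed that this can fail for Lagrangians of finite differentiability. His examples are akin to Whitney's function \cite{whitney}, which is not constant on a connected set of critical points, and Sard's theorem suggests that nothing similar happens in the class $C^\infty$. Mather singled out a Sard-type property of smooth Lagrangians because it would give semi-continuity (see the account in \cite[Section 1]{FFR}). Both were established in dimension at most three \cite{mather03,FFR,bernard}. In higher dimensions, as far as we know, the literature contains neither a proof of semi-continuity nor a $C^\infty$ counterexample.

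A related question concerns the following Lagrangians.

\begin{definition}
The {\bf Ma\~n\'e Lagrangian} of a vector field $X$ on a closed Riemannian manifold is $L_X(P,v)=\frac12\|v-X(P)\|^2$. We write $\Au_X$ for its Aubry set.
\end{definition}

Fathi asked whether $\Au_X$ always equals the chain recurrent set of $X$, and which condition on the dynamics forces all weak KAM solutions to be constant \cite[Section 1]{FFR}. For smooth fields in dimension at most three the two sets coincide, and the condition is that every point be chain recurrent \cite[Theorem 1.6]{FFR}.

We show that semi-continuity fails in the smooth category, and that the Aubry set can jump from a null set to the whole manifold.

\begin{thm}\label{thm:main}
There is $n_0$ such that for every $n\ge n_0$ there are $C^\infty$ vector fields $X,Y$ on $\T^n$ for which $\Au_X$ has Lebesgue measure zero, while
\[ \Au_{X+\eps Y}=\T^n\qquad\text{whenever } 0<|\eps|\le1. \]
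\end{thm}

The field $X$ refutes both of the statements just quoted in dimension $n$ (Corollary \ref{cor:fathi}). Theorem \ref{thm:main} also covers the two kinds of perturbation most common in the theory.

\begin{thm}\label{thm:coh}
Let $n\ge n_0+2$.

{\rm(a)} There are a $C^\infty$ Riemannian metric $g$ and closed one-forms $\omega_0,\omega_1$ on $\T^n$ such that the Aubry set of $\frac12g(v,v)-(\omega_0+\eps\omega_1)(v)$ is $\T^n$ for $0<|\eps|\le1$ and has measure zero for $\eps=0$.

{\rm(b)} There are a $C^\infty$ Tonelli Lagrangian $L$ and a $C^\infty$ function $V$ on $\T^n$ such that $\eps\mapsto\Au(L+\eps V)$ is not upper semi-continuous at $0$.
\end{thm}

Part of our method resembles the work of Artstein-Avidan, Sadovsky and Wyczesany \cite{ASW} on \emph{non-traditional costs}, namely costs that may equal $+\infty$. They regard a potential as a solution of a family of linear inequalities, and obtain it from bounds on sums along paths. We use the infinite values to impose constraints on a dynamical system, and choose the constraints so that the path sums are bounded for one system and for none of its perturbations.

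Throughout, $|\cdot|$ is the maximum norm, or the corresponding distance on a torus. Given a set $\Lambda$, a number $r>0$ and maps $F_\eps$, put
\begin{equation}\label{eq:cost}
c_\eps(z,z')=\begin{cases}|F_\eps(z)-z'|^2&\text{if }\dist(z,\Lambda),\ \dist(z',\Lambda),\ |F_\eps(z)-z'|\text{ are all less than }r,\\ +\infty&\text{otherwise.}\end{cases}
\end{equation}
The cost of a path $z_0,\dots,z_n$ is $\sum_t c_\eps(z_t,z_{t+1})$. Our main tool is the following theorem.

\begin{thm}\label{thm:tool}
There are a space $Z=\R^d\times\T^d\times\R^m$, whose first component we denote by $x$, a compact set $\Lambda\subset Z$, a number $r>0$, a smooth family of diffeomorphisms $F_\eps$ of $Z$ which preserve $x$, and a continuous function $W$ on $\R^d$ with $W(p)=0$ and $W(q)=1$ at two points $p,q$, such that:

{\rm(a)} For some constant $C$ there is $\varphi:Z\to\R$ with
\[ W(x)\le\varphi(z)\le W(x)+\tfrac14\quad\text{and}\quad\varphi(z')-\varphi(z)\le C\,c_0(z,z')\qquad\text{for all }z,z'\in Z. \]

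{\rm(b)} If $0<|\eps|\le1$, there are paths in $\Lambda$ from $\{x=p\}$ to $\{x=q\}$ of arbitrarily small $c_\eps$-cost.

{\rm(c)} For almost every $x\in\R^d$, no infinite orbit of $F_0$ in $\Lambda$ has first component $x$.
\end{thm}

Several older ideas enter the proof. Whitney-type sets were used in Aubry--Mather theory in \cite{BIK,mather04}. The maps $F_\eps$ simulate a Turing machine through the piecewise affine encoding of Moore \cite{moore}. The machine follows Hooper's device \cite{hooper} of replacing unbounded searches by recursive calls, and it is modeled on the SMART machine of Cassaigne, Ollinger and Torres-Avil\'es \cite{smart}. Its instructions are stored in a horseshoe of anti-integrable type \cite{AA}. We prove everything we need about these objects.

\medskip
\textbf{Structure of the paper}: Section \ref{sec:bk} recalls the Aubry set, the relevant linear inequalities and earlier results, and builds a function of Whitney type. In Section \ref{sec:main} we prove Theorem \ref{thm:tool} and deduce Theorem \ref{thm:main}. Section \ref{sec:sc} contains Theorem \ref{thm:coh} and the answer to Fathi's question.

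\section{Actions and potentials}\label{sec:bk}

\subsection{The Aubry set}
A Lagrangian on a closed connected manifold is Tonelli if it is superlinear in the fibers and has positive definite fiberwise Hessian. Let $h_T(P,P')$ be the least action $\int_0^TL(\gamma,\dot\gamma)\,dt$ of an absolutely continuous curve from $P$ to $P'$. There is a unique constant $\mathsf c_L$, the critical value, for which
\[ h(P,P')=\liminf_{T\to\infty}\big(h_T(P,P')+\mathsf c_LT\big) \]
is finite. The Aubry set is $\Au(L)=\{P:h(P,P)=0\}$, and each function $h(P,\cdot)$ is a weak KAM solution \cite[Section 1]{FFR}.

A Ma\~n\'e Lagrangian is non-negative and vanishes along orbits, so its critical value is $0$. Hence $P\in\Au_X$ if and only if there are loops at $P$ of arbitrarily long duration for which $\int\|\dot\gamma-X(\gamma)\|^2dt$ is arbitrarily small. This does not depend on the norm, and we shall use the maximum norm.

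\subsection{Linear inequalities}
In \cite[Theorem 1.2]{ASW}, a system $\alpha_{i,j}\le\psi_i-\psi_j$ with coefficients in $[-\infty,\infty)$ is solved under the assumption that the sums of $\alpha$ along paths with given endpoints are bounded above (with a further hypothesis for uncountable systems). We need the case of a uniform bound, which also controls the size of the solution. Here the classical formula suffices.

\begin{lem}\label{lem:ineq}
Let $\alpha:I\times I\to[-\infty,\infty)$ and $M\ge0$. Assume that $\sum_{t<n}\alpha(i_t,i_{t+1})\le M$ for every finite path $i_0,\dots,i_n$ in $I$. Then there is $\psi:I\to[0,M]$ with $\alpha(i,j)\le\psi(i)-\psi(j)$ for all $i,j$.
\end{lem}

\begin{proof}
Let $\psi(i)$ be the supremum of these sums over paths starting at $i$, the one-point path having sum $0$. Placing $i$ in front of a path starting at $j$ gives $\alpha(i,j)+\psi(j)\le\psi(i)$.
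\end{proof}

\subsection{Known results}
The positive results concern the \emph{Mather quotient}, the metric space obtained from $\Au(L)$ with the pseudo-distance $h(P,P')+h(P',P)$. Bernard \cite{bernard} proved upper semi-continuity at $L$ when this space is totally disconnected. For smooth $L$ this hypothesis holds in dimension at most three, and whenever the Aubry set consists of fixed and periodic orbits \cite{mather03,FFR}. It also holds for mechanical Lagrangians at the zero class \cite{sorrentino}, for generic Lagrangians \cite{BC}, and for geodesic Lagrangians of non-negative Ricci curvature \cite{CW}. For recent work on approximation of the Aubry set and on its relation to recurrence, see \cite{CM,TY,BSW}.

Any counterexample must violate Bernard's hypothesis. This does not by itself produce a discontinuity, since one also needs a perturbation which removes the obstruction and is small with all its derivatives. We shall not use the quotient.

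\subsection{An example of Whitney type}
From now on $d=21$. Points of $\R^d$ are also regarded as points of $\T^d=\R^d/\Z^d$.

\begin{lem}\label{lem:whitney}
There are a compact connected set $K\subset\R^d$, points $p,q\in K$, a compactly supported $C^1$ function $W$ with $W(p)=0$ and $W(q)=1$, a compact set $\hat K\subset\T^d$ and constants $\rho,C>0$ such that $\Omega=\{\theta\in\T^d:\dist(\theta,\hat K)>7\rho\}$ is non-empty and:

{\rm(i)} $3^kx\in\hat K$ for all $x\in K$ and $k\ge0$.

{\rm(ii)} If $\dist(x,K)\le3\rho$ and $\nabla W(x)\ne0$, there is $k\ge0$ with $3^kx\in\Omega$ and $|\nabla W(x)|\le C(3/1024)^k$.
\end{lem}

\begin{proof}
Let $Q=[-\frac12,\frac12]^d\subset\R\times\R^{d-1}$, $p=(-\frac12,0)$, $q=(\frac12,0)$ and $N=2^{20}$. List $\{-1,1\}^{d-1}$ as $a_1,\dots,a_N$ so that consecutive points differ in one coordinate. Put $f_i(x)=(x+(0,a_i))/9$ and $Q_i=f_i(Q)$. These are disjoint cubes in the interior of $Q$.

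For $1\le i<N$ let $\bar a_i=(a_i+a_{i+1})/2$, and let $9J_i$ be the polygonal arc through
\[ (\tfrac12,a_i),\ (1,a_i),\ (1,\bar a_i),\ (-1,\bar a_i),\ (-1,a_{i+1}),\ (-\tfrac12,a_{i+1}). \]
Let $9J_0$ pass through $(-\frac92,0),(-2,0),(-2,a_1),(-\frac12,a_1)$, and let $9J_N$ pass through $(\frac12,a_N),(2,a_N)$, $(2,0),(\frac92,0)$, in both cases changing one coordinate at a time. The arcs $J_0,\dots,J_N$ are disjoint, and they meet $\partial Q\cup\bigcup Q_i$ only at their endpoints $p,q,f_i(p),f_i(q)$. Write $J=\bigcup J_i$.

Set $K_0=Q$ and $K_{l+1}=J\cup\bigcup f_i(K_l)$. These compact connected sets decrease and contain $p,q$. Their intersection $K$ is therefore compact and connected, and it satisfies
\[ K=J\cup\textstyle\bigcup f_i(K),\qquad K\cap\partial Q=\{p,q\},\qquad K\cap Q_i=f_i(K). \]

Let $\Gamma\subset\T^d$ consist of the points with at most one coordinate outside $\frac13\Z$, and put $\hat K=K\cup3K\cup\Gamma\subset\T^d$. We have $3J\subset\Gamma$, $3\Gamma\subset\Gamma$ and $9f_i(x)=x$ in $\T^d$. So $3\hat K\subset\hat K$, which gives (i). On the cubes $Q_i$, all coordinates but the first have modulus in $[\frac1{18},\frac3{18}]$, so $\Gamma$ misses these cubes. Since $|x_2|\le\frac16$ on $K$, the second coordinate has modulus in $[\frac5{18},\frac7{18}]$ on $3f_i(K)$. So $3K$ misses the cubes as well, and
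\begin{equation}\label{eq:Khat}
\hat K\cap Q_i=f_i(K).
\end{equation}

Choose $W_0\in C_c^\infty(\R^d)$ equal to $0$ near $p$ and to $1$ near $q$. Choose a smooth $W_1$ which equals $W_0$ near the complement of the interior of $Q$, equals $i/N$ near $J_i$, and equals $(i-1+W_0\circ f_i^{-1})/N$ near $Q_i$. These prescriptions agree near the points where the sets meet. Consider the $C^1$ functions $w$ which equal $W_0$ outside $Q$. Send $w$ to the function equal to $(i-1+w\circ f_i^{-1})/N$ on each $Q_i$ and to $W_1$ elsewhere. This map contracts the $C^1$ distance by the factor $9/N=(3/1024)^2$. Its fixed point $W$ satisfies $W(p)=0$, $W(q)=1$ and
\begin{equation}\label{eq:grad}
\nabla W(f_i(y))=(9/N)\nabla W(y),\qquad y\in Q.
\end{equation}

Let $B_0$ be the closure of $\{y\notin\bigcup Q_i:\nabla W_1(y)\neq0\}$. It misses $J$ and the interiors of the $Q_i$, hence it misses $K$. By \eqref{eq:Khat}, the compact set $B=\bigcup f_i(B_0\cap Q)$ misses $\hat K$, and $\hat K\ne\T^d$. Choose $\rho$ so small that $\dist(B_0,K)>3\rho$, $B\subset\Omega$ and $\Omega\neq\emptyset$.

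A point $x$ as in (ii) is not in $B_0$, so it lies in some $Q_i$. By \eqref{eq:grad} it cannot lie in nested cubes of all generations. Hence $x=f_{i_1}\cdots f_{i_l}(y)$ with $l\ge1$ and $y\in Q\setminus\bigcup Q_i$, and \eqref{eq:grad} shows that $y\in B_0$ and $|\nabla W(x)|\le C(9/N)^l$. In $\T^d$ we have $9^{l-1}x=f_{i_l}(y)\in B$, so we may take $k=2(l-1)$.
\end{proof}

\section{A potential which disappears under perturbation}\label{sec:main}

\subsection{Reformulation of the problem}
By Lemma \ref{lem:ineq}, part (a) of Theorem \ref{thm:tool} will follow if the sums of $W(x')-W(x)-Cc_0(z,z')$ along paths are at most $\frac14$. Moving $x$ slowly costs almost nothing, so we must charge a path for the time it spends where $\nabla W\ne0$. By Lemma \ref{lem:whitney}, it is enough to test whether $3^kx\in\Omega$, for every $k$.

We compute $3^kx$ by adding $x$ to an angle $\theta$ exactly $3^k$ times. A Turing machine schedules these tests. Whatever its initial configuration, the $k$-th test must occur within a time exponential in $k$, and must tolerate errors exponentially small in $k$.

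\subsection{The combinatorial component of the proof}
Fix a finite set $\Theta\subset\T^d$ within distance $\rho$ of every point. The alphabet consists of a \emph{blank} $0$ and of \emph{markers} $\mathsf a_\vartheta,\mathsf b_\vartheta$, where $\vartheta\in\Theta$ is called the \emph{record}. The symbol $\#$ stands for any marker.

The head lies between two cells of a two-sided infinite tape. The two halves of the tape, read outwards from the head, are stacks $S^+$ and $S^-$. There are four states, $(\sA,\sigma)$ and $(\sB,\sigma)$ with $\sigma=\pm$. We call $S^\sigma$ the \emph{front} stack and $S^{-\sigma}$ the \emph{rear} stack. A configuration is written $\sA(u,v)$ or $\sB(u,v)$, where $u$ is the rear stack and $v$ the front stack. The rules are
\[
\begin{array}{lll}
\text{calls:}&\sA(u,0v)\to\sA(\mathsf a_\vartheta v,u),\qquad&\sB(0u,v)\to\sA(\mathsf b_\vartheta v,u),\\[2pt]
\text{turn:}&\sA(u,\#v)\to\sB(u,\#v),\\[2pt]
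\text{returns:}&\sB(\mathsf a_\vartheta u,v)\to\sA(0v,u),&\sB(\mathsf b_\vartheta u,v)\to\sB(v,0u).
\end{array}
\]
Calls and returns reverse $\sigma$, so the words $u$ and $v$ never change stacks. Each step pops one symbol and then pushes one symbol; a turn pops its marker and pushes it back. On the tape, a step rewrites one cell next to the head and moves the head by at most one cell. Exactly one rule applies to each configuration, and the only freedom is the choice of the record at a call. A sequence of consecutive steps is a \emph{run}.

\begin{lem}\label{lem:sweep}
For every $i\ge0$, the machine performs each of the transitions
\begin{equation}\label{eq:sweep}
\sA(0^i\#u,0v)\Rightarrow\sA(0^{i+1}\#u,v),\qquad\sB(0^{i+1}\#u,v)\Rightarrow\sB(0^i\#u,0v)
\end{equation}
in $3^{i+1}$ steps, preserving $\sigma$. We call these steps a {\bf sweep of level $i$}. A sweep of level $i$ contains exactly $3^i$ calls. It begins with a call and ends with a return that erases the marker written by that call. Every other return in it ends a smaller sweep contained in it. The head stays in the interval formed by the $i+1$ displayed blanks.
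\end{lem}

\begin{proof}
We use induction on $i$. In both cases the first step leads to $\sA(\mathsf mv,0^i\#u)$, where $\mathsf m$ is the new marker. Sweeps of the first kind, of levels $0,\dots,i-1$, lead to $\sA(0^i\mathsf mv,\#u)$. A turn and sweeps of the second kind, of levels $i-1,\dots,0$, lead to $\sB(\mathsf mv,0^i\#u)$. A return completes \eqref{eq:sweep}. There are $3+2\sum_{l<i}3^{l+1}=3^{i+1}$ steps and $1+2\sum_{l<i}3^l=3^i$ calls. The other claims follow from this description.
\end{proof}

\begin{prop}\label{prop:notrap}
Let $k\ge0$ and $T_k=4^{k+3}$. From any configuration, the machine completes a sweep of level $k$ within $T_k$ steps. Until it has done so, the head stays in an interval of length $3k+4$.
\end{prop}

\begin{proof}
Call a configuration \emph{large} if it has the form $\sA(0^ku,0v)$ or $\sB(0^{k+1}u,v)$. If here $u$ begins with a marker, a sweep of level $k$ starts at once. Otherwise the next step leads to $\sA(\#v,0^{k+1}u')$, and sweeps of levels $0,\dots,k$ follow. In both cases a sweep of level $k$ is completed within $3^{k+2}$ steps, with the head in an interval of length $k+2$.

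From a configuration which is not large, the machine makes a turn, a return, or a sweep of level less than $k$. Call each of these a \emph{move}; it takes at most $3^k$ steps. Follow the moves until one of them ends in a large configuration. Cut this sequence into \emph{rounds}, ending a round after each move which is a return. By \eqref{eq:sweep}, a round has at most $k$ sweeps of the first kind, then at most one turn, then at most $k$ sweeps of the second kind, and then its return. So it has at most $2k+2$ moves.

The \emph{block} is the maximal interval of blank cells around the head; it may be empty or infinite. Sweeps and turns restore the tape, so the block is the same between the moves of a round. The sweeps of a round take place in the $k$ cells of the block nearest to its rear end. Hence during a round the head stays in an interval of length $k+1$, and it stays in the block until the final return. That return erases a marker adjacent to the block. So the blocks of successive rounds are strictly increasing.

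It follows that at most $k+1$ rounds have a block of length at most $k$, and that during all of these the head stays in one interval of length $k+1$. Suppose that a round with a longer block is completed. At its return the front stack $v$ begins with $k+1$ blanks. The resulting configuration, $\sA(0v,u)$ or $\sB(v,0u)$, is large or becomes large after one turn.

Thus a large configuration is reached within $(k+2)(2k+2)+1$ moves. The total number of steps is at most $(2k^2+6k+14)3^k\le T_k$, and the head stays in an interval of length $(k+1)+(k+1)+(k+2)$.
\end{proof}

\subsection{The maps and the cost}
An \emph{instruction} consists of a state, a popped symbol and a pushed symbol which are compatible with the rules, together with a \emph{steering vector} $\beta\in\{-1,1\}^d$. The steering vector has no effect on the machine. Number the instructions $1,\dots,E$. A sequence of instructions is \emph{admissible} if each one starts in the state in which the previous one ends.

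Identify the symbols with distinct vectors in $\{0,1\}^D$, the blank being the zero vector. A stack $a_1a_2\cdots$ is encoded by $s=\sum_l4^{-l}a_l$, so that $|s|\le\frac13$. Pushing $a$ is the map $s\mapsto(s+a)/4$, and popping $a$ is its inverse $s\mapsto4s-a$. An instruction $e$ thus acts on the codes of the two stacks by affine maps $s^\pm\mapsto\lambda^\pm_es^\pm+m^\pm_e$, with $\lambda_e^\pm>0$. Let $\nu_e=1$ if $e$ is a call and $\nu_e=0$ otherwise, and let $\beta_e$ be its steering vector.

Choose smooth functions $\lambda^\pm>0$, $m^\pm$, $\nu$, $\beta$ and $\phi$ of a real variable $\eta$ such that, for $|\eta-e|\le\frac14$, the first four equal $\lambda^\pm_e,m^\pm_e,\nu_e,\beta_e$ and $\phi(\eta)=20E(\eta-e)$. On
\[ Z=\R^d\times\T^d\times\R^D\times\R^D\times\R^2,\qquad z=(x,\theta,s^+,s^-,\xi,\eta), \]
define the diffeomorphisms
\[ F_\eps(z)=\big(x,\ \theta+\nu(\eta)x+\eps\rho\beta(\eta),\ \lambda^+(\eta)s^++m^+(\eta),\ \lambda^-(\eta)s^-+m^-(\eta),\ \eta,\ \phi(\eta)-\xi\big). \]
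Let $\Lambda$ be the compact set of all $z$ for which there is an admissible pair of instructions $e',e$ such that:
\begin{itemize}
\item[(L1)] $\dist(x,K)\le\rho$, $|s^\pm|\le\frac13$, $|\xi-e'|\le\frac18$ and $|\eta-e|\le\frac18$.
\item[(L2)] If $e$ pops the symbol $a$ from $S^\sigma$, then $|4s^\sigma-a|\le\frac13$.
\item[(L3)] If $e$ is a call with record $\vartheta$, then $|\theta-\vartheta|\le2\rho$. If $e$ is a return with record $\vartheta$, then $\dist(\theta-\vartheta,\hat K)\le2\rho$.
\end{itemize}
Define $c_\eps$ by \eqref{eq:cost}, with a number $r\le\min(\rho,\frac1{100})$ to be fixed later. The constants in the next subsection do not depend on $r$.

\subsection{The unperturbed case}
Let $z_0,\dots,z_n$ be a path of finite $c_0$-cost, and put $\delta_t=|F_0(z_t)-z_{t+1}|<r$. Each $z_t$ determines an instruction $e_t$ with $|\eta_t-e_t|<\frac14$. It satisfies (L1)--(L3) for $e=e_t$, with $\frac13$ relaxed to $\frac25$, with $\frac18$ relaxed to $\frac18+r$, and with $\rho$ and $2\rho$ relaxed to $2\rho$ and $3\rho$. Since $|\xi_{t+1}-\eta_t|<r$, the sequence $(e_t)$ is admissible.

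\begin{lem}\label{lem:test}
There is $\kappa>0$ with the following property. If $t+T_k\le n$, and if $y\in\R^d$ satisfies $|y-x_t|\le\delta_t$ and $3^ky\in\Omega$, then
\[ \Sigma:=\sum_{l=t}^{t+T_k-1}\delta_l\ge\kappa\,64^{-k}. \]
\end{lem}

\begin{proof}
Consider the longest initial part of $e_t,\dots,e_{t+T_k-1}$ which is a run of the machine from some initial tape.

Suppose first that this run contains a sweep of level $k$, with first instruction $e_i$ and last instruction $e_j$. These two carry the same record, so (L3) gives $\dist(\theta_j-\theta_i,\hat K)\le6\rho$. There are $3^k$ calls among $e_i,\dots,e_{j-1}$, and $|x_l-y|\le2\Sigma$ throughout. Hence
\[ |\theta_j-\theta_i-3^ky|\le(2\cdot3^k+1)\Sigma. \]
As $3^ky\in\Omega$, we get $\Sigma\ge\rho\,3^{-k-1}$.

Suppose now that the run contains no such sweep. By Proposition \ref{prop:notrap} it is a proper initial part $e_t,\dots,e_{j-1}$, during which the height of each stack varies by at most $3k+4$. The instruction $e_j$ pops a symbol $a'$ from a stack $S^\sigma$ whose top symbol is some $a\ne a'$. This symbol $a$ was pushed during the run, for otherwise we could change it on the initial tape. Let $e_i$ be the instruction which last placed it there.

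Just before this push the code of $S^\sigma$ is a vector $w$ with $|w|\le\frac25$, by (L1) or (L2). The operations of $e_{i+1},\dots,e_{j-1}$ on $S^\sigma$ cancel in pairs. An error made in the meantime is multiplied, by time $j$, by $4$ to the power of a difference of heights. Therefore
\[ |4s^\sigma_j-(w+a)|\le4^{3k+5}\Sigma. \]
Since $|4s_j^\sigma-a'|\le\frac25$ and $|a-a'|=1$, we get $\Sigma\ge\frac154^{-3k-5}$.
\end{proof}

\begin{prop}\label{prop:bound}
There is a constant $C_1$ such that every path of finite $c_0$-cost satisfies
\[ W(x_n)-W(x_0)\le C_1\sum_{t<n}c_0(z_t,z_{t+1})+C_1r. \]
\end{prop}

\begin{proof}
Write $W(x_{t+1})-W(x_t)=\nabla W(y_t)\cdot(x_{t+1}-x_t)$ with $y_t$ on the segment $[x_t,x_{t+1}]$. Then $|y_t-x_t|\le\delta_t$ and $\dist(y_t,K)\le3\rho$. To each $t$ with $\nabla W(y_t)\ne0$ assign an integer $k$ as in Lemma \ref{lem:whitney}(ii), and let $I_k$ be the set of indices assigned to $k$.

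If $t\in I_k$ and $t+T_k\le n$, Lemma \ref{lem:test} gives $\delta_t\le\kappa^{-1}64^k\sum_{l=0}^{T_k-1}\delta_t\delta_{t+l}$. At most $T_k$ other indices belong to $I_k$. By the Cauchy--Schwarz inequality,
\[ \sum_{t\in I_k}\delta_t\le T_k\Big(\kappa^{-1}64^k\sum_{t<n}\delta_t^2+r\Big). \]
Since $W(x_n)-W(x_0)\le C\sum_k(3/1024)^k\sum_{t\in I_k}\delta_t$ and $4\cdot64\cdot3/1024<1$, summing over $k$ proves the claim.
\end{proof}

\subsection{The perturbed case}
When $\eps\ne0$, the steering vectors allow $\theta$ to behave as if $x$ were a nearby point of $K$.

\begin{prop}\label{prop:free}
If $0<|\eps|\le1$, there are paths in $\Lambda$ from $\{x=p\}$ to $\{x=q\}$ of arbitrarily small $c_\eps$-cost.
\end{prop}

\begin{proof}
As $K$ is connected, there are points $p=x^0,x^1,\dots,x^l=q$ in $K$ with $|x^{j+1}-x^j|\le|\eps|\rho$. Put $x^{l+1}=q$ and fix a large integer $i$. We build the path in stages $j=0,\dots,l$.

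In each stage, start the machine from the blank tape $\sA(0^\infty,0^\infty)$, with the sign $\sigma$ reached at the end of the previous stage. Let it make one call followed by sweeps of levels $0,\dots,i-1$. This takes some number $n_i\ge i$ of steps and ends in $\sA(0^i\#0^\infty,0^\infty)$. Let $s^\pm_t$ be the codes of the stacks. At the end of the stage both codes have norm at most $4^{-i-1}$, and we reset them to $0$. During stage $j$, let $x_t$ move from $x^j$ to $x^{j+1}$ in $n_i$ equal steps.

Let $\theta_t$ follow the rule $\theta_{t+1}=\theta_t+\nu_{e_t}x_t+\eps\rho\beta_{e_t}$ exactly. Compare it with the sequence $\bar\theta_{t+1}=\bar\theta_t+\nu_{e_t}x^j$, which has the same value at the start of the stage. Lift the difference $\Delta_t=\theta_t-\bar\theta_t$ to $\R^d$. Choose the steering vector so that each coordinate of $\eps\beta_{e_t}$ has sign opposite to that of $\Delta_t+\nu_{e_t}(x_t-x^j)$. Since $|x_t-x^j|\le|\eps|\rho$, induction gives $|\Delta_t|\le|\eps|\rho$.

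At each call choose a record within $\rho$ of $\bar\theta_t$. Every return in the stage ends a sweep of some level $k$, over which $\bar\theta$ increases by $3^kx^j\in\hat K$. Hence (L3) holds. So do (L2) and the conditions on $x$ and $s^\pm$ in (L1).

Stop at the first point of stage $l$, where $x=q$, and call its index $n$. We have an admissible sequence $e_0,\dots,e_n$; add a predecessor $e_{-1}$. Put $\eta_{-1}=e_{-1}$ and $\eta_{n+1}=0$. By the contraction principle, the equations
\[ \eta_t=e_t+\frac{\eta_{t-1}+\eta_{t+1}}{20E},\qquad0\le t\le n, \]
have a solution with $|\eta_t-e_t|\le\frac18$. Set $\xi_t=\eta_{t-1}$. Then all $z_t$ lie in $\Lambda$, and $F_\eps(z_t)$ differs from $z_{t+1}$ only through the motion of $x$ and the resets. For large $i$ the cost is at most $l(\rho^2/n_i+16^{-i})$, which tends to $0$.
\end{proof}

\subsection{Summary}
\begin{proof}[Proof of Theorem \ref{thm:tool}]
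Fix $r$ with $C_1r\le\frac14$, and put $\alpha(z,z')=W(x')-W(x)-C_1c_0(z,z')$. By Proposition \ref{prop:bound}, all path sums of $\alpha$ are at most $\frac14$. Lemma \ref{lem:ineq} gives $\psi:Z\to[0,\frac14]$ with $\alpha(z,z')\le\psi(z)-\psi(z')$, and $\varphi(z)=W(x)+\psi(z)$ satisfies (a). Part (b) is Proposition \ref{prop:free}.

Multiplication by $3$ is ergodic on $\T^d$, and $\Omega$ is open and non-empty. So for almost every $x$ there is $k$ with $3^kx\in\Omega$. An infinite orbit of $F_0$ in $\Lambda$ with this $x$ would contradict Lemma \ref{lem:test}, since all its errors $\delta_t$ vanish. This proves (c).
\end{proof}

\subsection{From the cost to a vector field}
The map $F_\eps$ is obtained by applying, in order, the time-one maps of the fields
\[ (\nu x+\eps\rho\beta)\partial_\theta,\qquad\sum_\pm(\log\lambda^\pm)s^\pm\partial_{s^\pm},\qquad\sum_\pm m^\pm\partial_{s^\pm},\qquad-\phi\,\partial_\xi,\qquad\tfrac\pi2(\eta\partial_\xi-\xi\partial_\eta). \]
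Run these one after another in the time interval $\frac14\le\tau\le\frac12$, using bump functions of $\tau$. Multiply by a cutoff in the Euclidean coordinates, equal to $1$ on a box containing all trajectories that start within $r$ of $\Lambda$. Then close up the Euclidean coordinates into sufficiently long circles.

We obtain a torus $\bar Z$ and a smooth field $b_\tau+\eps b'_\tau$ on it, depending on $\tau\in\T$. This field has no $x$-component and vanishes unless $\tau\in[\frac14,\frac12]$. Its period map agrees with $F_\eps$ within distance $r$ of $\Lambda$. We regard $W$ as a function on $\bar Z$.

Let $M_0=\T\times\bar Z\times[-1,1]$, with coordinates $(\tau,z,\zeta)$. Choose a smooth $G\ge0$ on $M_0$ whose zero set is the closed set
\[ \{\zeta=0,\ \tau\in[\tfrac14,1]\}\ \cup\ \{\zeta=0,\ z\in\Lambda\}\ \cup\ \{\zeta\ge0,\ x=p\}\ \cup\ \{\zeta\le0,\ x=q\}. \]
Let $\chi(\zeta)$ be smooth, positive on $(-1,1)$, equal to $1$ on $[-\frac12,\frac12]$, and vanishing to infinite order at $\pm1$. Define $X$ and $Y$ by
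\[ X+\eps Y=\chi(\zeta)\big(\partial_\tau+b_\tau+\eps b'_\tau+G\,\partial_\zeta\big). \]
By reflection, these fields extend smoothly to the double $M$ of $M_0$, a torus of dimension $n_0=2d+2D+4$. Folding $M$ onto $M_0$ does not change the action of a curve. Along orbits $x$ is constant and $\zeta$ is non-decreasing. The \emph{top} $\{\zeta=1\}$ and the \emph{bottom} $\{\zeta=-1\}$ are connected sets of rest points.

\begin{lem}\label{lem:barrier}
There is $\kappa'>0$ such that $\mathcal S=\int|\dot\gamma-X(\gamma)|^2dt\ge\kappa'$ for every curve $\gamma$ from $\{\zeta\ge\frac12\}$ to $\{\zeta\le-\frac12\}$.
\end{lem}

\begin{proof}
Choose open neighborhoods $V_p,V_q$ of $p,q$, with $W<\frac18$ on $\overline V_p$ and $W>\frac78$ on $\overline V_q$. Let $g_0>0$ be the minimum of $G$ on the compact set
\[ \mathcal K=\{x\notin V_p\cup V_q,\ \tau\in[\tfrac1{16},\tfrac3{16}],\ \dist(z,\Lambda)\ge r/2\}, \]
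and let $a=\min(\frac12,\frac{g_0}{100})$. We assume that $\mathcal S$ is small in terms of these data and reach a contradiction. Write $R=\dot\gamma-X(\gamma)$. On any time interval of length at most $4$ we have $\int|R|\le2\sqrt{\mathcal S}$.

Restrict $\gamma$ to an interval on which $\zeta$ goes from $a$ to $-a$ and $|\zeta|\le a$. On $\{\frac a2\le\zeta\le a,\ x\notin V_p\}$ we have $G\ge g_1$ for some $g_1>0$, so that there
\[ |R|^2\ge(\dot\zeta-G)^2\ge-4g_1\dot\zeta. \]
If $\mathcal S<2g_1a$, it follows that $x$ visits $V_p$ before $\zeta$ first reaches $\frac a2$. In the same way, $x$ visits $V_q$ after $\zeta$ last equals $-\frac a2$. So there is an interval $[t',t'']$ on which $x$ travels from $\overline V_p$ to $\overline V_q$ while avoiding $V_p\cup V_q$. Its length exceeds $4$, because $|\dot x|\le|R|$.

Lift $\tau$ to $\R$. Let $t_0<\dots<t_n$ be the first times in $[t',t''-1]$ at which $\tau$ equals the successive integers not smaller than $\tau(t')$. Since $|\dot\tau-1|\le|R|$, we have $t_0\le t'+2$, $t_{j+1}\le t_j+2$ and $t_n\ge t''-3$. Put $z_j=z(t_j)$.

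Suppose that $\dist(z_j,\Lambda)\ge r$ for some $j$. On $[t_j,t_j+\frac16]$ the field $b_\tau$ vanishes along $\gamma$, so $z$ moves by at most $2\sqrt{\mathcal S}$. Hence $\gamma(t)\in\mathcal K$ for $t-t_j\in[\frac1{12},\frac16]$. During this time $\zeta$ increases by at least $g_0/12-2\sqrt{\mathcal S}>2a$, which is impossible. So all $z_j$ lie within $r$ of $\Lambda$.

Let $R_j=\int_{t_j}^{t_{j+1}}|R|$. Then $|t_{j+1}-t_j-1|\le R_j$ and $\sum R_j^2\le2\mathcal S$. Gronwall's inequality, applied to the coordinates $(\tau,z)$, gives $|F_0(z_j)-z_{j+1}|\le CR_j<r$. The path $z_0,\dots,z_n$ therefore has $c_0$-cost at most $C\mathcal S$, and Theorem \ref{thm:tool}(a) yields $\varphi(z_n)-\varphi(z_0)\le C\mathcal S$.

On the other hand, $x(t_0)$ and $x(t_n)$ lie within $2\sqrt{\mathcal S}$ of $\overline V_p$ and $\overline V_q$ respectively. So $W(x(t_0))\le\frac14$ and $W(x(t_n))\ge\frac34$, whence $\varphi(z_n)-\varphi(z_0)\ge\frac14$. This is a contradiction for small $\mathcal S$.
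\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
It suffices to treat $n=n_0$, since we may take the product with a torus on which both fields vanish.

\emph{The set $\Au_X$ is null.} Let $P$ be a point with $|\zeta|<1$ whose component $x$ differs from $p,q$ and is as in Theorem \ref{thm:tool}(c). Almost every point is of this kind. Along the orbit of $P$, the coordinate $\zeta$ has limits as $t\to\pm\infty$. Suppose that one of them lies in $(-1,1)$. Then $G$ vanishes on the corresponding limit set. An orbit in that limit set has $\zeta=0$, and has $z\in\Lambda$ whenever $\tau\in(0,\frac14)$. This gives an infinite orbit of $F_0$ in $\Lambda$ with first component $x$, contrary to the choice of $x$.

Hence, for some $T$, the orbit of $P$ has $\zeta>\frac12$ at time $T$ and $\zeta<-\frac12$ at time $-T$. Consider a loop at $P$ of duration greater than $2T$ and of small action. By Gronwall's inequality it stays close to this orbit during its first and last $T$ units of time. Its middle part then goes from $\{\zeta>\frac12\}$ to $\{\zeta<-\frac12\}$, contradicting Lemma \ref{lem:barrier}. So $P\notin\Au_X$.

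\emph{The set $\Au_{X+\eps Y}$ is everything.} Fix $0<|\eps|\le1$ and let $X_\eps=X+\eps Y$. Write $P\rightsquigarrow P'$ if there are curves from $P$ to $P'$ with arbitrarily small $\int|\dot\gamma-X_\eps|^2$. Any two points of the top are related in this way, by moving slowly, and so are any two points of the bottom. The field $X_\eps+\delta\partial_\zeta$ carries any point to the top within time $2/\delta$, with action at most $2\delta$. Backwards in time it carries any point to the bottom. So for every $P$ we have
\[ \text{bottom}\rightsquigarrow P\rightsquigarrow\text{top}. \]

It remains to descend from the top to the bottom. Take a path $z_0,\dots,z_n$ in $\Lambda$ as in Theorem \ref{thm:tool}(b). Since $G=0$ on $\{\zeta\ge0,x=p\}$, the backward orbit of $(0,z_0,0)$ under $X_\eps-\delta\partial_\zeta$ reaches the top in time $1/\delta$. Thus top $\rightsquigarrow(0,z_0,0)$. In the same way, $(0,z_n,0)\rightsquigarrow$ bottom.

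To go from $(0,z_j,0)$ to $(0,z_{j+1},0)$, keep $\zeta=0$ and $\dot\tau=1$. Follow the flow until $\tau=\frac12$, when $z=F_\eps(z_j)$, and then move to $z_{j+1}$ at constant speed. We have $G=0$ all along this curve, so its action is $2c_\eps(z_j,z_{j+1})$. The sum of these actions is arbitrarily small, and so top $\rightsquigarrow$ bottom.

We have found loops of arbitrarily small action through every point. They can be made arbitrarily long by waiting at a rest point. Hence $\Au_{X_\eps}=M$.
\end{proof}

\section{Special cases}\label{sec:sc}

We keep the fields $X$ and $Y$ constructed above, on a torus $M$ of any dimension at least $n_0$, and write $X_\eps=X+\eps Y$. We first show that the parameter $\eps$ can be realized as a cohomology class, or as the coefficient of a function added to the Lagrangian.

\begin{proof}[Proof of Theorem \ref{thm:coh}]
(a) On $M\times\T^2$, with coordinates $(P,t_0,t_1)$, take $\omega_i=dt_i$ and
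\[ g=\|dP-X\,dt_0-Y\,dt_1\|^2+dt_0^2+dt_1^2. \]
The field $U_\eps=(X_\eps,1,\eps)$ satisfies $g(U_\eps,\cdot)=\omega_0+\eps\omega_1$. Therefore
\[ \tfrac12g(v,v)-(\omega_0+\eps\omega_1)(v)=\tfrac12g(v-U_\eps,v-U_\eps)-\tfrac12(1+\eps^2), \]
and the Aubry set in question is $\Au_{U_\eps}$. Projecting loops to $M$ shows that $\Au_{U_\eps}\subset\Au_{X_\eps}\times\T^2$. Conversely, a loop of duration $T$ in $M$ lifts to a loop in $M\times\T^2$ with additional action $O(1/T)$: let $t_0,t_1$ have constant speeds within $1/T$ of $1$ and $\eps$. So $\Au_{U_\eps}=\Au_{X_\eps}\times\T^2$, and Theorem \ref{thm:main} applies.

(b) On $M\times\T$, with coordinates $(P,w)$, let $f(w)=\sin2\pi w$, $V=-2f$ and
\[ L=\tfrac12\|\dot P-X-f(w)Y\|^2+\tfrac12\dot w^2+f(w)^2. \]
For $|\eps|\le1$, the Lagrangian $L+\eps V+\eps^2$ is bounded above and below by positive multiples of
\[ \|\dot P-X_\eps\|^2+\dot w^2+(f(w)-\eps)^2. \]
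It vanishes at some rest points, so its critical value is $0$. A curve of duration at least $1$ which starts where $f(w)\ne\eps$ has action bounded away from zero. It follows that $\Au(L+\eps V)=\Au_{X_\eps}\times\{f=\eps\}$. As $\eps\to0$ with $\eps\ne0$, these sets accumulate at every point of $M\times\{0\}$, whereas $\Au(L)=\Au_X\times\{0,\frac12\}$.
\end{proof}

We turn to Fathi's question. A point is \emph{chain recurrent} if, for all $\delta,T>0$, it lies on a closed chain of orbit segments of duration at least $T$, joined by jumps smaller than $\delta$.

\begin{cor}\label{cor:fathi}
For every $n\ge n_0$ there is a $C^\infty$ vector field $X$ on $\T^n$ for which every point is chain recurrent, $\Au_X$ has measure zero, and $L_X$ has a non-constant weak KAM solution.
\end{cor}

\begin{proof}
Fix $P$, $\delta$ and $T$. For $\eps\neq0$ there is a loop at $P$ of duration at least $T$ whose action $\mathcal S$ with respect to $X_\eps$ is as small as we wish. Cut it into pieces of duration between $T$ and $2T$. By Gronwall's inequality, each piece stays within $C(T)(|\eps|+\sqrt{\mathcal S})$ of an orbit segment of $X$. Taking $\eps$ and $\mathcal S$ small shows that $P$ is chain recurrent.

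The set $\Au_X$ is null by Theorem \ref{thm:main}. If $P$ lies in the top, the weak KAM solution $h(P,\cdot)$ of $L_X$ vanishes at $P$, and it is positive on the bottom by Lemma \ref{lem:barrier}.
\end{proof}

The dimension $n_0$ is large, and we have not tried to reduce it. Our construction says nothing about dimensions $4\le n<n_0$, and because it uses cutoff functions it does not apply to real-analytic Lagrangians.

\end{document}
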